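\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newcommand{\eps}{\varepsilon}
\newcommand{\A}{\mathbb A}
\newcommand{\LL}{\mathbb L}
\newcommand{\one}{\mathbf 1}
\newcommand{\nn}{\mathbf n}
\newcommand{\pf}[1]{\medbreak\noindent\textbf{Proof of #1.}}

\begin{document}
\title{Fourier's law for the Lorentz gas with rotating disks at high density}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the periodic Lorentz gas with freely rotating disks, a deterministic interacting particle system, in a channel of length $L$ between two reservoirs. We prove that, when first the particle density and then $L$ tend to infinity, the gas stays in local equilibrium and follows a nonlinear system of heat and particle diffusion equations for as long as their solution is smooth. The currents obey Fourier's and Fick's laws with a symmetric positive definite Onsager matrix. The temperature variations may be arbitrarily large. For nearby reservoirs the steady law holds uniformly in time. The main tool is the random billiard of Khanin and Yarmola, which emerges from the deterministic dynamics with self-consistent thermostats.
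\end{abstract}

\section{Introduction}
A central goal in the study of open mechanical systems is to obtain Fourier's law from microscopic dynamics \cite{BLR}. For Lorentz gases with fixed scatterers diffusive transport is a theorem \cite{LS,DN}, but each particle keeps its energy and no local temperature forms. Among deterministic interacting systems, the heat equation has been derived for rarefied hard spheres with temperature variations that vanish in the limit \cite{BGS,DHM}, and, in linear form and on average, for a harmonic chain with chaotic external forcing \cite{CLO}. The Lorentz gas with rotating disks \cite{RKN,MLL,LLM} was proposed as a simple mechanical system with realistic transport. Simulations in \cite{LLM} show local equilibrium, currents of order $1/L$, Onsager symmetry, and transport coefficients proportional to $\rho T^{1/2}$, $\rho T^{3/2}$ and $\rho T^{5/2}$. Nonlinear profiles for such systems were derived in \cite{EY,LY} under assumptions that include local equilibrium, and a Boltzmann-type closure was studied in \cite{CE}. This paper proves all of these transport properties in the limit of high density. To our knowledge none of them had been derived from the dynamics in any regime.

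In this system point particles move freely among pinned disks. At a collision the normal velocity of the particle is reversed, and its tangential velocity is exchanged with the rim velocity of the disk. Thus every particle receives the tangential velocity of the preceding visitor to the same disk. Randomness enters only through the initial state and the reservoirs.

Khanin and Yarmola \cite{KY} studied the random billiard in which this velocity is instead drawn from a prescribed Gaussian, and Yarmola \cite{Y} showed that its steady state mixes sub-exponentially because of slow particles. Heat conduction was left open there. We show that at high density successive visitors to a disk become independent. Each disk then acts as a thermostat of this kind, whose distribution is produced by the gas itself.

Section \ref{sect:settings} contains the model and the results, and section \ref{sect:proof} the proofs. In \ref{sub:chain}--\ref{sub:cell} we analyze the linearized dynamics, using the potential of \cite{KY}, and construct the transport coefficients and boundary layers of Milne type \cite{BCN}. In \ref{sub:entropy} we apply Yau's relative entropy method \cite{Yau}. In \ref{sub:local} we turn the resulting integral bounds into pointwise ones, in the spirit of Guo \cite{Guo}. In \ref{sub:density} we derive the kinetic description for arbitrarily long times. This uses collision trees and cluster translations as in \cite{Lanford,BGSS}, but no series has to be summed. The steady profiles are found in \ref{sub:steady}.

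The density is sent to infinity first, and we obtain no rate in this limit. Fourier's law at fixed density, and the existence of an invariant measure at fixed density, are not proved here.

\section{Settings and Results}\label{sect:settings}
Let $\Gamma$ be the complement in $\mathbb T^2$ of finitely many disjoint closed disks, and let $|\Gamma|$ be its area. We assume bounded horizon: every long enough segment meets the interior of a disk. Lift the table to $\mathbb R\times\mathbb T$. The \emph{cell} $j$ of a disk is the integer part of the first coordinate of its center. A flight between two disks has length $\sigma\in[\sigma_{\min},\sigma_{\max}]$ and changes the cell by an amount $\Delta$ with $|\Delta|\le j_0$.

At a point $q\in\partial D$ let $u>0$ be the modulus of the normal component of the velocity $v$, and $w$ its counterclockwise tangential component. We label a flight by its departure $z=(t,q,u,w)$ and write $z'=(t',q',u',w')$ for its arrival. The map $z\mapsto z'$ preserves
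\[ d\mu=dt\,d\mu_0,\qquad d\mu_0=u\,dq\,du\,dw .\]
Define $U$ by $(Uf)(z')=f(z)$.

The disks with $0<j<L$ rotate. Each has a rim velocity $\omega$, with an arbitrary fixed initial value, and energy $\omega^2/2$. Particles have unit mass. A collision reverses the normal velocity and exchanges $w$ with $\omega$; this is the rule used in \cite{LLM,EY}. The remaining disks are reservoirs, which absorb and emit particles. We call $z$ \emph{active} if $0<j<L$ and $t\ge0$, and write $\A(t)$ for the set of active points up to time $t$.

Put $\psi=(\psi_0,\psi_1)=(1,|v|^2/2)$. For $\lambda=(\alpha,-1/T)$ with $T>0$, the Maxwellian $M_\lambda=e^{\lambda\cdot\psi}$ has temperature $T$ and density $\rho=2\pi Te^\alpha$. In \ref{sub:cell} we construct a $2\times2$ matrix $(\ell_{ab})$ that depends only on $\Gamma$.

\begin{definition}
A profile is a smooth solution $\lambda(\tau,x)$, on $[0,\tau_*]\times[0,1]$, of
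\begin{equation}\label{pde}
|\Gamma|\,\partial_\tau(\rho,\rho T)+\partial_xJ=0,\qquad J=-\LL(\lambda)\,\partial_x\lambda,\qquad \LL_{ab}=\ell_{ab}\,\rho\,T^{a+b+1/2}.
\end{equation}
We extend it to all $(\tau,x)$ by its value at the nearest point of the domain, and put $\eps=1/L$ and $M^\eps(z)=M_{\lambda(\eps^2t,\eps j)}(v)$.
\end{definition}

\begin{definition}
In the gas with density parameter $n$, the flights with non-active departure form a Poisson process of intensity $nM^\eps d\mu$. All other flights are produced by the collision rule.
\end{definition}

Thus at time $0$ the gas is in local equilibrium with parameters $\lambda(0,\cdot)$, and the reservoirs emit Maxwellian fluxes with parameters $\lambda(\tau,0)$ and $\lambda(\tau,1)$. Only these initial and boundary values enter the dynamics.

\begin{definition}
For $0\le j<L$ let $s_j=1$ on flights from cells $\le j$ to cells $>j$, $s_j=-1$ on the opposite flights, and $s_j=0$ otherwise. The integrated particle and energy current $Q_j(t)$ is the sum of $s_j\psi$ over the flights departing during $[0,t]$.
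\end{definition}

Our results are the following.

\begin{theorem}\label{main}
The matrix $(\ell_{ab})$ is symmetric and positive definite. Let $\lambda$ be any profile with $\tau_*<\infty$. For all large $L$ and all $t\le\tau_*L^2$, the following limits hold in probability as $n\to\infty$: the empirical measure of the particles in $[1,L)\times\mathbb T$, divided by $n$, converges weakly to a non-random density $f_L(t,\mathbf x,v)$, and $Q_j(t)/n$ converges to a non-random $\bar Q_j(t)$. As $L\to\infty$,
\begin{align}
&\sup_{t,\;0<j<L}\ \int_{[j,j+1)\times\mathbb T}\int(1+|v|^2)\,\bigl|f_L(t,\mathbf x,v)-M_{\lambda(t/L^2,\,j/L)}(v)\bigr|\,dv\,d\mathbf x\to0,\label{lte}\\
&\sup_{t,\;0\le j<L}\ \Bigl|\frac{\bar Q_j(t)}L-\int_0^{t/L^2}J(\tau,j/L)\,d\tau\Bigr|\to0.\label{fourier}
\end{align}
\end{theorem}

\begin{theorem}\label{steady}
For any reservoir parameters $\lambda_-,\lambda_+$ there is exactly one stationary profile with these boundary values, and Theorem \ref{main} applies to it for every $\tau_*$. Let $J$ be its current. If $\lambda_+$ lies in a neighborhood of $\lambda_-$, which does not depend on $L$, then for large $L$ the limits $f_L$ and $\bar Q_j$ exist for all $t\ge0$, (\ref{lte}) holds uniformly in $t\ge0$, and
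\[ \lim_{L\to\infty}\ \sup_{t\ge L^2,\;j}\ \bigl|L\,\bar Q_j(t)/t-J\bigr|=0 .\]
\end{theorem}

When the particle current $J_0$ vanishes, the heat current is
\[ J_1=-\kappa\,\partial_xT,\qquad \kappa=\rho\sqrt T\,\det(\ell)/\ell_{00}>0 .\]

\section{Proofs of Theorems \ref{main} and \ref{steady}}\label{sect:proof}
We will see that the limiting density $f$ of flights with respect to $\mu$ equals $M^\eps$ at non-active points, and at active points solves
\begin{equation}\label{kin}
f=\frac{A(t,q,u)\,B(t,D,w)}{F(t,D)},\quad A=\int Uf\,dw,\quad B=\int_{\partial D}\!\int Uf\,u\,du\,dq,\quad F=\int B\,dw .
\end{equation}
We study (\ref{kin}) in \ref{sub:chain}--\ref{sub:local} and derive it from the particle system in \ref{sub:density}. Pointwise statements are meant almost everywhere.

\subsection{The thermostat chain}\label{sub:chain}
Fix a Maxwellian $M$ of temperature $T$. A \emph{state} of type $0$, $1$ or $2$ is a point $(t,D)$, $(t,q,u)$ or $(t,D,w)$, respectively. The states carry the marginals of $M d\mu$. Let $E_i$ be the conditional expectation given the state of type $i$. Since $(q,u)$ and $w$ are independent given $(t,D)$, the operator $P=E_1+E_2-E_0$ is the orthogonal projection onto the \emph{additive} functions $y_1(t,q,u)+y_2(t,D,w)$. If $1+h$ is a product of a function of $(t,q,u)$ and a function of $(t,D,w)$, then
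\begin{equation}\label{prod}
h-Ph=\frac{(E_1h-E_0h)(E_2h-E_0h)}{1+E_0h}.
\end{equation}
The linearization of (\ref{kin}) at $M$ is therefore $h=PUh$.

On functions $y=(y_0,y_1,y_2)$ of the state define $(Ky)_i=E_iU(y_0+y_1+y_2)$. One step of $K$ samples the missing variables, follows a flight, and reads off a state of each type. Its transitions from type $1$ to type $1$ form the chain of \cite{KY} at constant temperature. Time reversal $\mathcal R:(t,w)\mapsto(-t,-w)$ commutes with $P$ and conjugates $U$ to $U^{-1}$ and $K$ to $K^*$. For $\gamma,\theta\in(0,1)$ let
\[ V_0=1,\qquad V_1=\max(1,u^{-\gamma})\,e^{\theta u^2/2T},\qquad V_2=e^{\theta w^2/2T}.\]

\begin{proposition}\label{prop:chain}
The following hold locally uniformly in $M,\gamma,\theta$.

(i) There are $C,c>0$ such that $E_i[\one_H\,U(V_1V_2)]\le C(E_i\one_H)^cV_i$ for every set $H$. In particular $KV\le CV$.

(ii) There are $\vartheta<1$ and $N_0$ such that $KV\le\vartheta V$ where $V>N_0$.

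(iii) For every $\eta>0$ there are $k,N$ and positive kernels with $K^k=K'+K''$, such that $K'V\le\eta V$ and $K'^*V\le\eta V$. The kernel $K''$ has density at most $N$, and vanishes unless the elapsed time and the values of $V$ at both ends are at most $N$.
\end{proposition}

Call a flight \emph{regular} if it is tangent to no disk. Near a regular flight $z\mapsto z'$ is an analytic change of coordinates. Let $\partial_{u'},\partial_{w'}$ be the corresponding coordinate vector fields.

\begin{lemma}\label{lem:trans}
Fix a state, with $w\ne0$ if it has type $2$, and a non-zero covector $\zeta$ in its variables. Then $\zeta(\partial_{u'})\ne0$ and $\zeta(\partial_{w'})\ne0$ for almost every flight leaving this state.
\end{lemma}

We first deduce the proposition from the lemma.

\pf{Prop.~\ref{prop:chain}}
By scaling we take $T=1$, and by time reversal we follow flights forward. Lift a flight to the plane. Let $o,R$ and $o',R'$ be the centers and radii of its two disks, and $d=q-o'$. Conservation of angular momentum about $o'$ gives
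\begin{equation}\label{geom}
\begin{gathered}
R'w'=d\times v=Rw+(o-o')\times v,\\
R'^2u'^2=R'^2|v|^2-(d\times v)^2=|d|^2(e_1\times v)(v\times e_2),
\end{gathered}
\end{equation}
where $e_1,e_2$ are the unit directions of the tangents from $q$ to the second disk. Hence $u'^2\ge c|v|\min_e|e\times v|$, where $e$ ranges over boundedly many directions determined by $q$.

Let $0<p<1$. For Gaussian $w$ one has $E|a+bw|^{-p}\le C(|a|+|b|)^{-p}$. Thus $E_1|e\times v|^{-p}\le C\max(1,u^{-p})$, while $E_1|v|^{-p}\le C\min(1,u^{-p})$. By Cauchy--Schwarz,
\[ E_1u'^{-p}\le Cu^{-p/2}.\]
If instead $(u,w)$ is fixed and $q$ is uniform, then for each target disk $w'/|v|=a+b\sin\phi$, with $b\ge1$ and $\phi$ uniform. This falls in an interval of length $s$ with probability at most $C\sqrt s$. So $E_2u'^{-p}\le C$, and $u',|w'|\to\infty$ in $E_2$-probability as $|w|\to\infty$. These bounds hold for any temperature of the sampled variables. Since $u'^2+w'^2=u^2+w^2$, they give (i) when $H$ is everything. H\"older's inequality with slightly larger $\gamma,\theta$ gives (i) in general, and the uniform integrability needed next.

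For (ii), the same bounds show that $KV/V\to0$ as $|w|\to\infty$ in type $2$ and as $u\to0$ in type $1$. As $u\to\infty$ in type $1$ they give
\[ KV/V=E_1e^{\theta(w^2-w'^2)/2}+o(1).\]
Up to an arbitrarily small error we may restrict to bounded $w$ and $w'$. Such flights are nearly normal at both ends. For given $q$ they therefore all reach the same disk, and by (\ref{geom}) $w'$ is an affine function of $w$ with slope of modulus $b=|d|/R'+o(1)\ge1+c$. The Gaussian integral is largest when this function vanishes at $0$, and it then equals $(1-\theta+\theta b^2)^{-1/2}<1$.

For (iii), fix a starting state and a sequence of types. Let $\mathcal N_l$ be the space of covectors at the $l$-th state that annihilate its derivatives in all the variables sampled so far. Pull back a covector of $\mathcal N_{l+1}$ to the last flight. It annihilates the newly sampled directions, so it comes from a covector of $\mathcal N_l$. It also annihilates $\partial_{u'}$ or $\partial_{w'}$. By Lemma \ref{lem:trans}, a given non-zero element of $\mathcal N_l$ is almost surely not obtained in this way, so the dimension drops. Almost surely all flights are regular, and $w\ne0$ after the first step. Hence $\mathcal N_4=0$ almost surely.

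The fourth state is thus a submersion of the sampled variables on a compact set of probability as close to $1$ as we wish, and the same set serves for nearby starting states. Since $\{V\le N_0\}$ is compact modulo translations, $\one_{V\le N_0}K^4$ is the sum of a kernel of bounded density and a kernel of arbitrarily small mass. By H\"older's inequality the latter is also small on $V$. Insert this in
\[ K^k=(\one_{V>N_0}K)^{k-4}K^4+\sum_{l<k-4}(\one_{V>N_0}K)^l\,\one_{V\le N_0}K^{k-l}.\]
The first term maps $V$ to at most $C\vartheta^kV$. Composition with $K$ keeps densities bounded, because $K1=K^*1=3$. So, up to a part that is small on $V$, the kernel $K^k$ has bounded density and maps some $V^{p}$, $p>1$, to a bounded function. We may then discard large values of $V$ at either end. We may also discard long times, by (i) and the bound
\begin{equation}\label{slow}
E_i\one_{|v|\le s}\le Cs .
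\end{equation}
Take for $K''$ the minimum of $K^k$ and the kernel of density $N$ on the set described in (iii). For large $N$ we get $K'V\le\eta V$, and time reversal gives the bound on $K'^*$. $\square$

\pf{Lemma \ref{lem:trans}}
Write $\zeta=a_0dt+a_1dq+a_2du+a_3dw$. Let $\nn$ be the outer normal at $q$, let $\perp$ denote rotation by $\pi/2$, and let $s=t'-t$. Vary the velocity by a vector $e$, keeping $(t',q')$ fixed. From $q=q'-sv$ we find
\[ \delta t=\frac su\,e\cdot\nn,\quad \delta q=-\frac su\,e\cdot v^\perp,\quad \delta u=e\cdot\nn+\frac wR\delta q,\quad \delta w=e\cdot\nn^\perp-\frac uR\delta q .\]
The value of $\zeta$ on this variation is $e\cdot Z$, where
\[ Z=\frac su(a_0\nn-\hat a\,v^\perp)+Z_0,\qquad Z_0=a_2\nn+a_3\nn^\perp,\qquad \hat a=a_1+\frac{a_2w-a_3u}R .\]
The normal at $q'$ is parallel to $d+sv$. So we must show that $Z\cdot(d+sv)$ and $Z\times(d+sv)$ are almost never zero.

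We vary $w$ with $(q,u)$ fixed in types $0$ and $1$, and $u$ with $(q,w)$ fixed in type $2$. The time $s$ is a root of $|v|^2s^2+2(d\cdot v)s+|d|^2-R'^2$. By (\ref{geom}) the discriminant is not a square, so this polynomial is irreducible over the rational functions of the variable. If one of our two quadratics in $s$ vanishes on a set of positive measure, it is a multiple of this polynomial. Comparing leading and constant coefficients gives, identically in the variable,
\[ a_0(|d|^2-R'^2)=(Z_0\cdot d)|v|^2\quad\text{or}\quad \frac{a_0w+\hat a|v|^2}u\,(|d|^2-R'^2)=(Z_0\times d)|v|^2 .\]

In types $0$ and $1$ we have $a_3=0$. The first identity gives $a_0=0$ and $a_2\,\nn\cdot d=0$. The middle coefficient must then vanish too, that is, $\hat a\,v^\perp\cdot d=a_2u^2$. If $a_2\ne0$, then $v^\perp\cdot d$ is a non-zero constant while $\hat a$ is not constant. So $a_2=0$, and then $a_1=0$. In the second identity the cubic term gives $a_2=0$, and then $a_0=a_1=0$.

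In type $2$ we have $a_1=a_2=0$, and either identity gives $a_0=0$. What remains is $a_3\,\nn^\perp\cdot d=0$ or $a_3(|d|^2-R'^2-R\,\nn\cdot d)=0$. Since $d=o-o'+R\nn$, both coefficients of $a_3$ are non-constant affine functions of $\nn$. They vanish for at most two $q$. $\square$

\medbreak
The operator $(PUP)^{k+1}$ factors through a signed kernel dominated by $K^k$. By (iii) and Schur's test, for a suitable $k$,
\begin{equation}\label{split}
(PUP)^{k+1}=\mathcal K'+\mathcal K'' ,
\end{equation}
where $\mathcal K'$ has norm at most $1/4$, both in $L^2(Md\mu)$ and in the norm $\sup|y|/(V_1+V_2)$. The operator $\mathcal K''$ factors through a bounded kernel of finite range, so it is compact when followed by restriction to bounded $t$ and $j$. Both operators commute with translations in $t$ and $j$, and the same decomposition holds on translation invariant functions.

\subsection{Rigidity}\label{sub:rigid}

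\begin{proposition}\label{prop:rigid}
If $h$ is locally square integrable and additive, and $Uh=h$ for all times and all disks, then $h=\xi\cdot\psi$ for a constant $\xi\in\mathbb R^2$.
\end{proposition}

\pf{Prop.~\ref{prop:rigid}}
We first show that $h$ is analytic. The analytic wave front set of a solution of a homogeneous linear equation with analytic coefficients lies in the characteristic set \cite[Theorem 8.6.1]{H}. Near a regular flight $\partial_{u'}\partial_{w'}h=0$, so each $\zeta$ in the wave front set of $h$ has $\zeta(\partial_{u'})\zeta(\partial_{w'})=0$. The distributions $\partial_qh$ and $\partial_uh$ do not depend on $w$. Their wave front sets are thus invariant under translation in $w$ and have no $dw$ component, so they are empty by Lemma \ref{lem:trans}. In the same way $\partial_wh$ is analytic for $w\ne0$. There $h$ is locally an analytic function plus a function of $t$, and the lemma with $\zeta=\pm dt$ shows that the latter is analytic. Finally, some regular flight leaves each disk with $w=0$ and arrives with $w'\ne0$. By additivity $h$ is analytic on all of $\{u>0\}$.

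Choose a tangent line to a disk $D$ whose next intersections with disks, in both directions, are transversal. The values of $h$ at these two intersections are analytic functions of the nearby free trajectories. They agree on trajectories that miss $D$, hence also on those that cut through $D$. So $h$ takes equal values where such a trajectory enters and leaves $D$:
\[ h\bigl(t+2Ru^{-1}\cos^2\phi,\ q+R(\pi-2\phi),\ u,w\bigr)=h(t,q,u,w),\qquad \phi=\arctan(w/u).\]
By analyticity this holds everywhere on $D$. Thus $\partial_qh$, which does not depend on $w$, is invariant under a curve of translations of $(t,q)$ whose tangents span the plane. It is therefore constant in $(t,q)$, and zero because $q$ is periodic.

Now view $h$ near a regular flight as a solution of the free transport equation in $(t,\mathbf x,v)$. It is invariant under infinitesimal rotations about two different centers, and these generate all Euclidean motions. So it depends only on $u^2+w^2$, and by additivity it is affine in this variable. Hence $h=\xi_D\cdot\psi$ on each disk, with equal constants on disks joined by a regular flight. If the constants were not all equal, a shortest segment between two disks with different constants would be such a flight. $\square$

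\medbreak
The \emph{box} $p=(j,i)\in\mathbb Z^2$ consists of the points $z$ in cell $j$ with $i\le t<i+1$. Let $\|\cdot\|_p$ be the norm of $L^2(Md\mu)$ on it. The \emph{window} of $p$ is the union of the boxes $p'$ with $|p'-p|\le j_0$ in the maximum norm.

\begin{proposition}\label{prop:compact}
Suppose that, for every box $p$ and every $s>0$, as $l\to\infty$,
\[ \limsup\|h_l\|_p\le C(1+|p|)^3,\quad \|h_l-Ph_l\|_p\to0,\quad \|\one_{|v|>s}(Uh_l-h_l)\|_p\to0 .\]
Then a subsequence of $h_l$ converges in norm on every box to some $\xi\cdot\psi$.
\end{proposition}

\pf{Prop.~\ref{prop:compact}}
By Prop.~\ref{prop:rigid}, a weak limit has the form $\xi\cdot\psi$. Subtracting it, we may assume that $y_l=Ph_l$ tends weakly to zero. Put $\Pi=P(\one_{|v|>s}U+\one_{|v|\le s})P$. This operator has finite range, and $y_l-\Pi y_l\to0$ on every box. By (\ref{slow}), $\|\Pi-PUP\|\le C\sqrt s$, and removing the flights with $|v|\le s$ from the factor $U$ in $\mathcal K''$ has a similarly small effect. For small $s$, (\ref{split}) then writes $\Pi^{k+1}$ as the sum of two operators of finite range, one of norm at most $1/2$ and one locally compact. Taking the $N$-th power gives $\limsup\|y_l\|_p\le C_p2^{-N}N^4$ for every $N$. $\square$

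\medbreak
To pass from compactness to inequalities we use the following observation. Given numbers $m_p\ge0$, call $p$ \emph{$N$-dominant} if $m_{p'}\le10(1+|p-p'|)^2m_p$ whenever $|p-p'|\le N$. Any other $p$ satisfies $m_p^2\le10^{-2}\sum_{|p'-p|\le N}(1+|p-p'|)^{-4}m_{p'}^2$. If the weights $\Omega_p$ vary by at most a factor $2$ over distance $N$, and the sums are finite, it follows that
\begin{equation}\label{dominant}
\sum_p\Omega_pm_p^2\le2\sum_{p\ N\text{-dominant}}\Omega_pm_p^2 .
\end{equation}
The same holds on $\mathbb Z$.

\subsection{Transport coefficients and boundary layers}\label{sub:cell}
In this subsection functions do not depend on time. We first take them periodic in $j$, with the scalar product of $L^2(Md\mu_0)$ on one cell. By (\ref{split}), $I-PUP$ is Fredholm. Since $U$ is unitary, Prop.~\ref{prop:rigid} shows that its kernel and cokernel are spanned by $\psi_0,\psi_1$. Reversing a flight changes the sign of $\Delta$, so $U(\Delta\psi)=-\mathcal R(\Delta\psi)$ and $\langle\Delta\psi_a,\psi_b\rangle=0$. Hence there are unique additive $\chi=(\chi_0,\chi_1)$, orthogonal to $\psi$, such that
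\[ P\nu=0,\qquad \nu:=U(\chi-\Delta\psi)-\chi=(U-I)(j\psi+\chi).\]
Define
\begin{equation}\label{onsager}
\LL_{ab}=\langle\Delta\psi_a,\tfrac12\Delta\psi_b-\chi_b\rangle .
\end{equation}
Scaling of velocities gives the form stated in (\ref{pde}). We have $\chi=(I-PUP)^{-1}\mathcal RP(\Delta\psi)$, and $(I-PUP)^{-1}\mathcal R$ is self-adjoint, so $\LL$ is symmetric. From $\|\xi\cdot(\chi-\Delta\psi)\|^2=\|\xi\cdot\chi\|^2+\|\xi\cdot\nu\|^2$ we get $\xi\cdot\LL\xi=\frac12\|\xi\cdot\nu\|^2$. If this vanishes, Prop.~\ref{prop:rigid} applies to $\xi\cdot(j\psi+\chi)$ and forces $\xi=0$. So $\LL$ is positive definite.

By (\ref{split}), the inverse of $I-PUP$ on additive functions orthogonal to $\psi$ is also bounded in the norm $\sup|y|/(V_1+V_2)$, for all small $\gamma,\theta$. For a fixed such norm $PU$ is smooth in $T$, since differentiation inserts polynomials in the sampled variables. Therefore $\chi$ is smooth in $T$. Together with all its $T$-derivatives it is \emph{tame}, meaning bounded by $C_\gamma\max(1,u^{-\gamma})e^{\gamma|v|^2}$ for every $\gamma>0$.

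We now drop periodicity and write $\|\cdot\|_j$ for the norm on cell $j$.

\begin{lemma}\label{lem:layer}
For every $\xi\in\mathbb R^2$ and $\eta>0$ there are $c^-\in\mathbb R^2$ and a bounded additive $Y^-$, supported in finitely many cells, such that $y=\one_{j\ge1}\bigl(\xi\cdot(j\psi+\chi)+c^-\cdot\psi+Y^-\bigr)$ satisfies
\[ \sum_{j\ge1}j^{1/2}\|P(Uy-y)\|_j<\eta .\]
\end{lemma}

\pf{Lemma \ref{lem:layer}}
Only finitely many terms are non-zero. By Hahn--Banach it suffices to show that a continuous functional which annihilates the contributions of all $c^-$ and $Y^-$ is zero. After time reversal, such a functional is an additive $h$ with
\[ \|h\|_j\le Cj^{1/2}\ \text{ and }\ P(Uh-h)=0\ \text{ for }j\ge1,\qquad h=0\ \text{ for }j\le0,\qquad \Phi_0(\psi h)=0,\]
where $\Phi_j(h)=\int s_jhM\,d\mu_0$. The difference $\Phi_{j-1}(h)-\Phi_j(h)$ is the integral of $(Uh-h)M$ over cell $j$. Hence $\Phi_j(\psi h)=0$ for all $j$, and $\Phi_{j-1}(h^2)-\Phi_j(h^2)=d_j^2$, where $d_j=\|Uh-h\|_j$. Also $\Phi_j$ vanishes on functions of $|v|$. Let $m_j$ be the distance from $h$ to the span of $\psi$ on the cells within $j_0$ of $j$, attained at $\xi_j\cdot\psi$. Then
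\[ \sum_{l\le j}d_l^2=-\Phi_j(h^2)=-\Phi_j\bigl((h-\xi_j\cdot\psi)^2\bigr)\le m_j^2 .\]

There is $N$ such that $m_j^2\le N\sum_{|l-j|\le N}d_l^2$ for every $N$-dominant $j$. Otherwise, since $|\xi_j-\xi_{j+1}|\le C(m_j+m_{j+1})$, translates of $(h-\xi_j\cdot\psi)/m_j$ would satisfy the hypotheses of Prop.~\ref{prop:compact} while staying at distance $1$ from the span of $\psi$. For small $a>0$, (\ref{dominant}) and summation by parts now give
\[ \sum e^{-aj}m_j^2\le C\sum e^{-aj}d_j^2\le Ca\sum e^{-aj}m_j^2<\infty .\]
So all $m_j$ vanish, and $h=0$. $\square$

\subsection{The entropy estimate}\label{sub:entropy}
Let $C_1=\sup(|\partial_\tau\lambda|+|\partial_x\lambda|+|\partial_x\lambda|^2+|\partial_x^2\lambda|)$. We treat two cases together. In case I, $\tau_*<\infty$. In case II, $\tau_*=\infty$, the profile is stationary with values in a fixed compact set, and $C_1$ is small. Put
\[ W=\max(1,u^{-1/2})\,e^{-\beta|v|^2},\qquad W'=We^{\beta|v|^2/2},\qquad \beta=1/(4\max T).\]

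Fix $\eta>0$. In this subsection constants $C,c$ do not depend on $\eta$, while $O(\cdot)$ and $o(1)$ refer to $\eps\to0$ at fixed $\eta$. Apply Lemma \ref{lem:layer} with $M=M_{\lambda(\tau,0)}$ and $\xi=\partial_x\lambda(\tau,0)$, and its mirror image at the right end. The inequality of the lemma is open in $\tau$ and convex in $(c^-,Y^-)$, so a partition of unity makes $c^\pm,Y^\pm$ smooth in $\tau$. In case II we take them constant. Let $\Lambda=\lambda+\eps(1-x)c^-+\eps xc^+$, extended like $\lambda$. Set $g=M^\eps$ at non-active points, and at active points
\[ \log g=\Lambda\cdot\psi+\eps[\chi_\Lambda\cdot\partial_x\Lambda]+\eps Y^-+\eps Y^+,\qquad(\tau,x)=(\eps^2t,\eps j).\]
The bracket means that the two summands of this additive function are truncated at $\pm\eps^{-1/2}$. Thus $\log g$ is additive. \emph{Boundary cells} are the active cells within $j_0$ of a reservoir or of the support of $Y^\pm$; the others are \emph{bulk cells}. For $p=(j,i)$ put
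\[ M_p=M_{\Lambda(\eps^2i,\eps j)},\qquad \Theta=(Ug-g)/M_p,\qquad e_i=\eps(1+i)^{-4/3}+\eps^{13/5}.\]

\begin{lemma}\label{lem:g}
The following hold at each time in an active box $p$. Here $P,\nu$ refer to $M_p$, and errors in $\Theta$ are measured in $L^2(e^{-\beta|v|^2}d\mu_0)$.

(a) $|\Theta|\le\eps Z+C\eps^2/|v|$, where every moment of $Z$ under $W'd\mu_0$ is $O(1)$.

(b) In bulk cells $\Theta=\eps\,\nu\cdot\partial_x\Lambda+O(\eps^2+e_i)$.

(c) In boundary cells $\|P\Theta\|_j\le\eps b_j+O(\eps^2+e_i)$, with $\sum_j\min(j,L-j)^{1/2}b_j\le2\eta$.

(d) In bulk cells, for $|\xi|\le\beta/2$,
\[ \Bigl|\int_{\text{cell}}(e^{\xi\cdot\psi}-1)(Ug-g)\,d\mu_0\Bigr|\le CC_1\eps^2|\xi|^2+O(e_i)|\xi| .\]
\end{lemma}

\pf{Lemma \ref{lem:g}}
A flight arriving at $(\tau,x)$ departed from $(\tau-\eps^2\sigma/|v|,\ x-\eps\Delta)$. Tame functions of either end of a flight have all moments, so the truncation costs less than any power of $\eps$. Also $1/|v|$ is square integrable. Flights that departed before time $0$ lack the corrections of order $\eps$. They have $|v|\le C/t$, a set of measure $Ct^{-3}$, so by H\"older's inequality they cost $O(\eps(1+i)^{-4/3})$. Taylor expansion to first order now gives (a), (b) and (c).

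For (d), write the integral of $Ug$ in departure coordinates and expand to second order in $x$ and first order in $\tau$. The remainder in $\tau$ is absent in case II. In case I it is at most $C\eps^2|v|^{-1}\min(1,(|v|t)^{-1})$, up to a factor that is bounded for small $v$ and has all moments. Its norm is $O(\eps^2(1+i)^{-1/2})=O(e_i)$. For $\Phi=\Phi(|v|)$ the term of order $\eps$ vanishes, because $\Delta$ is odd. We obtain
\begin{multline*}
\int\Phi\,(Ug-g)\,d\mu_0\\=-\eps^2\int\Phi\Bigl(\frac\sigma{|v|}\partial_\tau M_\Lambda+\partial_x\bigl(M_\Lambda(\Delta\chi-\tfrac12\Delta^2\psi)\cdot\partial_x\Lambda\bigr)\Bigr)d\mu_0+O(e_i)\|\Phi\|_j .
\end{multline*}
Since $\int(\sigma/|v|)\psi M\,d\mu_0=|\Gamma|(\rho,\rho T)$, equations (\ref{pde}) and (\ref{onsager}) show that the last integral is $O(\eps)$ for $\Phi=\psi$. Expanding $e^{\xi\cdot\psi}-1$ gives (d). $\square$

\medbreak
Suppose now that, for some $t\le\tau_*L^2$,
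\begin{equation}\label{hyp}
f\ge0\ \text{ solves (\ref{kin}) on }\A(t),\qquad|f-M^\eps|\le\delta_0W\ \text{ there}.
\end{equation}
Put $r=f/g$ on $\A(t)$ and $r=1$ elsewhere, and let $\varphi=\sqrt r$. Define
\[ m_p^2=\min_{|\xi|\le\beta/2}\int_{\text{window of }p}(\varphi-e^{\xi\cdot\psi/2})^2M_p\,d\mu,\qquad d_p^2=\int_{p}(U\varphi-\varphi)^2\,Ug\,d\mu ,\]
and let $\xi_p$ be a minimizer. We use the weight $\Omega(s)=\exp\bigl(a\eps^2(\min(s,t+1)-t)\bigr)$ and write $\|m\|^2=\sum_{p=(j,i)}\Omega(i)m_p^2$, and similarly $\|d\|$ and $\|\xi\|$.

\begin{proposition}\label{prop:entropy}
There are $\delta_0>0$ and $a\neq0$, independent of $\eta$, such that (\ref{hyp}) implies $\|m\|+\eps\|\xi\|\le C\eta+o(1)$. Consequently, for each $N$, the integral of $|f-M^\eps|\,d\mu$ over any one cell and the times $[t-N,t]$ tends to $0$ with $\eps$. Both statements are uniform in $t$, $f$ and the cell.
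\end{proposition}

\pf{Prop.~\ref{prop:entropy}}
We will take $a<0$ in case I and $a>0$ in case II. In both cases the sum of $\Omega(i)$ over the relevant times is at most $C_a\eps^{-2}$.

\emph{Coercivity.} At bounded distance from $p$, the weights $g$, $M_p$, $M_{p'}$ agree up to a factor $2$ for $|v|\le\eps^{-1/3}$. By (\ref{hyp}), larger speeds contribute less than any power of $\eps$. Since $(\varphi-1)^2\le|r-1|$, the norm of $\varphi-1$ on a cell is at most $C\delta_0^{1/2}$ at each time. So for small $\delta_0$ the minimizer $\xi_p$ is small and interior. Put
\[ \tilde M=M_pe^{\xi_p\cdot\psi},\qquad h=\varphi e^{-\xi_p\cdot\psi/2}-1,\]
and let $\tilde P$ be the projection for $\tilde M$. In $L^2(\tilde Md\mu)$ on the window, $h$ has norm $m_p$ and is orthogonal to $\psi$. We also have $h^2\tilde M\le CW'$. Since $1+h$ is a product, (\ref{prod}) gives, at each time and on each cell,
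\begin{equation}\label{quad}
\|h-\tilde Ph\|_j\le C\|h\|_j^2\le C\delta_0^{1/2}\|h\|_j .
\end{equation}
Neighboring windows overlap, so $|\xi_p-\xi_{p'}|\le C(m_p+m_{p'})$ for neighbors. Moreover $\xi_p=m_p=0$ if the window misses $\A(t)$. Summing along a row or a column, we get for active boxes
\begin{equation}\label{poincare}
|\xi_p|^2+m_p^2\le C\min(j,L-j)\sum_{j'}m_{(j',i)}^2,\qquad |\xi_p|^2+m_p^2\le C(1+i)\sum_{i'\le i}m_{(j,i')}^2 .
\end{equation}
Summation along rows also gives $\eps\|\xi\|\le C\|m\|$.

We claim that for some $N$ and $\delta_0$, independent of $\eta$, and all small $\eps$, every $N$-dominant $p$ satisfies $m_p^2\le N(\sum_{|p'-p|\le N}d_{p'}^2+\eps^4)$. If not, take counterexamples with $N\to\infty$, $\delta_0\to0$, and $\eps$ as small as we please. Translate $p$ to the origin, and rescale time and velocity so that $\tilde M$ has temperature $1$. The functions $h/m_p$ satisfy the three hypotheses of Prop.~\ref{prop:compact}: the first by dominance, the second by (\ref{quad}), and the third because the claim fails. Their limit has norm $1$ on the limiting window, lies in the span of $\psi$, and is orthogonal to it. This is impossible. By (\ref{dominant}) we conclude that
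\begin{equation}\label{coercive}
\|m\|^2\le C\|d\|^2+o(1).
\end{equation}

\emph{Entropy balance.} Let $\Psi(r)=r\log r-r+1\ge(\sqrt r-1)^2$. On an active disk $\log r$ is additive, and $f$ and $Uf$ have the same marginals. Hence $\int(Uf-f)\log r\,d\mu_0=0$, and
\[ \int\bigl(Ug\,\Psi(Ur)-g\,\Psi(r)\bigr)d\mu_0=\int Ug\;r\,\Psi(Ur/r)\,d\mu_0-\int(r-1)(Ug-g)\,d\mu_0 .\]
Multiply by $\Omega$ and integrate over $\A(t)$. Flights entering $\A(t)$ have $\Psi(r)=0$. Flights leaving it control the part of $d$ that lies outside $\A(t)$. This gives
\begin{equation}\label{balance}
\tfrac12\|d\|^2+\int_{\A(t)}g\Psi(r)\bigl(\Omega(z)-\Omega(z')\bigr)d\mu\ \le\ \mathcal E:=\int_{\A(t)}\Omega\,(r-1)(Ug-g)\,d\mu .
\end{equation}

\emph{The error $\mathcal E$.} In a bulk box write $r-1=(e^{\xi_p\cdot\psi}-1)+e^{\xi_p\cdot\psi}(2h+h^2)$. Lemma \ref{lem:g}(d) bounds the first term. Since $P\nu=0$ and $\nu$ has all moments, $\|\tilde P\nu\|_j\le C|\xi_p|$. So (a), (b) and (\ref{quad}) bound the term linear in $h$ by
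\[ CC_1\eps|\xi_p|m_p+O(\eps^2+e_i)m_p+O(\eps)m_p^2 .\]
For the quadratic term we use (a), separating the sets $Z>\eps^{-1/2}$ and $|v|<\eps^{3/2}$:
\[ \int_ph^2|\Theta|\tilde M\,d\mu\le C\eps^{1/2}m_p^2+O(\eps^4)+C\eps^2\!\int_{|v|<\eps^{3/2}}\!\frac{W'}{|v|}\,d\mu_0=C\eps^{1/2}m_p^2+O(\eps^4).\]

In boundary boxes we argue in the same way with $\xi=0$ and $h=\varphi-1$, using (c) in place of (b). By the first bound in (\ref{poincare}) and Cauchy--Schwarz, they contribute at most $C_a\eta\|m\|+o(1)(1+\|m\|^2)$ in total.

Next we sum the bulk terms. The terms $\eps^2m_p$ and $\eps^{13/5}(|\xi_p|+m_p)$ contribute $O(\eps^{1/10})\|m\|$. For $i>\eps^{-2}$ we have $e_i\le2\eps^{13/5}$. For $i\le\eps^{-2}$, the second bound in (\ref{poincare}) shows that the terms $\eps(1+i)^{-4/3}(|\xi_p|+m_p)$ contribute $O(\eps\cdot\eps^{-1/3}\cdot\eps^{-1/2})\|m\|$. Altogether
\begin{equation}\label{error}
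\mathcal E\le CC_1\bigl(\eps^2\|\xi\|^2+\eps\|\xi\|\,\|m\|\bigr)+C_a\eta\|m\|+o(1)(1+\|m\|^2).
\end{equation}

\emph{Case I.} The integrand on the left of (\ref{balance}) is non-negative. Keeping only $1\le|v|\le2$, we bound the integral below by $c|a|\eps^2(\|\xi\|^2-C\|m\|^2)$. For $|a|$ large, (\ref{coercive})--(\ref{error}) give the first assertion.

\emph{Case II.} Let $Z_1=(1+|v|^2+|\log u|)/|v|$. By (\ref{hyp}), $\Psi(r)\sigma/|v|\le CZ_1(\varphi-1)^2$. So flights with $Z_1\le\eps^{-2}$ contribute at least $-Ca(\eps^2\|\xi\|^2+\|m\|^2)-o(1)$ to the integral in (\ref{balance}). For the other flights write $\Omega(z')-\Omega(z)$ as the integral of $d\Omega/ds$. At any moment, those in progress carry a total $g\Psi(r)$ of at most
\[ CL\int_{Z_1>\eps^{-2}}Z_1W\,d\mu_0\le C\eps ,\]
since $Z_1^2W$ is integrable. As $\eps\|\xi\|\le C\|m\|$, the first assertion follows when $a$ and $C_1$ are small.

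Finally, $\xi_p=0$ for $i>t+j_0$. Hence $|\xi_p|+m_p\le C_N\|m\|$ for $i\ge t-N-1$. The integral in the second assertion is therefore at most $C_N\eta+o(1)$, and it does not depend on $\eta$. $\square$

\subsection{Local equilibrium and currents}\label{sub:local}

\begin{proposition}\label{prop:kin}
For large $L$, equation (\ref{kin}) has a solution $f\ge0$ on $\A(\tau_*L^2)$, and $\sup|f-M^\eps|/W\to0$ as $L\to\infty$.

Fix a large $L$ and a finite $t\le\tau_*L^2$. Let $f^S=\one_{|v|\le S}M^\eps$ at non-active points, and on $\A(t)$ let
\begin{equation}\label{kinS}
f^S=\one_{|v|\le S}\,(F-\varpi)AB/F^2,\qquad 0\le\varpi(\cdot,D)\le1/S,
\end{equation}
where $A,B,F$ are the marginals of $Uf^S$. Then $\sup|f^S-f|/W'\to0$ as $S\to\infty$, uniformly in $\varpi$.
\end{proposition}

\pf{Prop.~\ref{prop:kin}}
For each Maxwellian $M$ of the profile take $\gamma=1/2$ and $\theta=1-2\beta T$, so that $MV_1V_2=e^\alpha W$.

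\emph{Extension.} Suppose that $|f-M^\eps|\le\delta W$ on $\A(t)$. For times in $[t,t+t_0]$ write $f=M(1+y_1)(1+y_2)/(1+y_0)$, where $M$ is the value of $M^\eps$ on the given disk at time $t$. Then (\ref{kin}) is the fixed point equation $y_i=E_i(Uf/M-1)$, which preserves $1+y\ge0$. We use the norm $\sup|y|/V$.

The unknown enters only through flights of duration less than $t_0$. For small $t_0$, Prop.~\ref{prop:chain}(i),(ii) show that this part of $K$ has norm at most $\vartheta$. Between the two ends of such a flight $MV_i$ changes by at most $C\eps W$. Hence the map has Lipschitz constant $\vartheta+C\varrho+C\eps$ on the ball of radius $\varrho$. It sends $0$ to a point of norm $C\delta+o(1)$, because flights lasting more than $\eps^{-1/2}$ contribute $o(1)$, by (i) and (\ref{slow}). So for small $\delta$ and $\eps$ the solution extends to $\A(t+t_0)$, uniquely in the ball, with $|f-M^\eps|\le C_0\delta W$. Here $t_0$ and $C_0$ are fixed.

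\emph{Improvement.} Given a disk and a time, let $M$ be the value of $M^\eps$ there. Use this single Maxwellian to define $y_i=E_i(f/M-1)$ at all states that can be reached backwards by at most $k$ flights, each of duration at most $\eps^{-1/2}$. At non-active states $|y|\le o(1)V$. At active ones, (\ref{kin}), (\ref{prod}) and (i) give
\[ |y|\le K|y|+(C\delta^2+o(1))V,\]
with $K$ restricted to such flights. Iterate $k$ times and apply (iii). The term $K''|y|$ is bounded by the integral of $|f-M|$ over boundedly many earlier boxes, which is $o(1)$ by Prop.~\ref{prop:entropy} if $C_0\delta\le\delta_0$. Therefore
\[ |f-M^\eps|\le(C\eta\delta+C_\eta\delta^2+o(1))W ,\]
with $\eta$ as in (iii). Choosing $\eta$, then $\delta$, then $\eps$ small, we recover the bound $\delta W$ on $\A(t+t_0)$. Induction from $t=0$ proves the first assertion, since $\delta$ can be arbitrarily small.

\emph{Stability.} The contraction estimate also holds with $W'$ in place of $W$, and for the map defined by (\ref{kinS}). By (i) this map is Lipschitz in the earlier values of the solution. Since $f\le CW$, the function $f$ solves (\ref{kinS}) up to an error $C(S^{-1}+e^{-\beta S^2/2})W'$. After finitely many time steps we obtain a solution of (\ref{kinS}) close to $f$. It is the only solution, because its flights last at least $\sigma_{\min}/S$. $\square$

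\medbreak
Let $f_L(t,\mathbf x,v)$ be the value of $f$ on the flight through $(t,\mathbf x,v)$, and let $\bar Q_j(t)$ be the integral of $s_j\psi f\,d\mu$ over the times $[0,t]$. The integral in (\ref{lte}) is at most
\[ C\int|v|^{-1}(1+|v|^2)\bigl(o(1)+\min(1,\eps^2/|v|)\bigr)W\,d\mu_0 ,\]
which proves (\ref{lte}).

For the currents, let $p=(j,i)$ be a box whose window meets only bulk cells. For given $\Delta$, the sums of $s_j$ and of $s_j\,(j'-j-\frac12)$ over the departure cell $j'$ are $\Delta$ and $-\Delta^2/2$. By (\ref{onsager}), $\int s_j\psi g\,d\mu_0=\eps J+O(\eps^2)$. Functions of $|v|$ carry no current, and $f=ge^{\xi_p\cdot\psi}(1+h)^2$. Hence the currents of $f$ and $g$ during $[i,i+1)\cap[0,t]$ differ by $O(m_p+\eps|\xi_p|+\eps^2)$. By Prop.~\ref{prop:entropy} and Cauchy--Schwarz, the sum of these errors over the last $O(L^2)$ values of $i$, averaged over $j$, is $O(L^{1/2})$. Thus, for each $t$, the difference in (\ref{fourier}) is uniformly small for at least one $j$.

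Particle number and energy are conserved by (\ref{kin}). So $\bar Q_{j-1}(t)-\bar Q_j(t)$ is the change, between times $0$ and $t$, of the integral of $\psi f$ over the flights in progress towards cell $j$. As in the proof of (\ref{lte}), this integral is $|\Gamma|(\rho,\rho T)+o(1)$, uniformly. Summing over $j$ and using (\ref{pde}) gives (\ref{fourier}) for all $j$.

In case II the same argument shows that the increment of $\bar Q_j$ over any time interval $I$ of length at most $L^2$ is $|I|J/L+o(L)$, uniformly. Adding these increments gives the limit in Theorem \ref{steady}.

\subsection{The high density limit}\label{sub:density}
Fix a large $L$ and a finite $t\le\tau_*L^2$. It remains to show that $f$ describes the particles. We use two facts about a Poisson process $\mathcal I$ of intensity $\iota$ \cite[Theorems 4.4 and 18.7]{LP}. The Mecke formula states that the expected sum of $H(z_1,\dots,z_k;\mathcal I)$ over tuples of distinct points equals $\int\mathbb E\,H(z_1,\dots,z_k;\mathcal I\cup\{z_1,\dots,z_k\})\,d\iota^k$. The Poincar\'e inequality states that $\operatorname{Var}H\le\int\mathbb E\bigl(H(\mathcal I\cup\{z\})-H(\mathcal I)\bigr)^2d\iota$. Here $\mathcal I$ consists of the \emph{inputs}: the flights with non-active departure that are in or near the channel during $[0,t]$. Their total intensity is $O(n)$.

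Any other flight inherits $(t,q,u)$ from the arrival of its \emph{mother}, the previous flight of the same particle. It inherits $w$ from its \emph{father}, the flight that hit the disk just before the mother. (The first hit on each disk is an exception.) We identify a flight with its genealogy, and call the open time interval between the arrivals of its parents its \emph{gap}. Simultaneous and tangential hits have probability zero, and conservation of energy bounds the number of collisions.

In the \emph{truncated} dynamics we delete a particle at the start of a flight if its speed exceeds $S$, or if it leaves an active disk that had no hit in the preceding time $S/n$. Flights then last at least $\sigma_{\min}/S$, so genealogies have bounded size.

When comparing two runs, call a flight \emph{discrepant} if it occurs in only one of them. A discrepant flight is an input, or was deleted in the other run, or has a discrepant parent, or has a discrepant flight arriving in its gap. Each discrepant arrival accounts in this way for at most three new discrepant flights. In particular, adding one input changes boundedly many flights of the truncated run.

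A \emph{diagram} is a finite set of formal flights of speed at most $S$. Each is either an input, called a \emph{leaf}, or the child of an ordered pair of distinct flights of the diagram that \emph{meet}, that is, arrive at the same disk in $\A(t)$ within time $S/n$. The \emph{meetings} are the classes generated by this relation, singletons included. The graph of the diagram has the meetings and the starting points of the leaves as vertices, and the flights as edges.

\begin{lemma}\label{lem:cycle}
For each $k$, the expected number of diagrams with at most $k$ flights whose graph is connected and contains a cycle is $o(n)$.
\end{lemma}

Assuming Lemma \ref{lem:cycle}, we identify the limit of the truncated dynamics and then remove the truncation.

\emph{The truncated limit.} Let $G_n(s,D)$ be the minimum of $S$ and $n$ times the time since the last hit on $D$ before $s$. Adding one input changes $\int\zeta G_n\,ds$ by $O(1/n)$ for bounded $\zeta$. The same holds for $n^{-1}\sum\zeta(z)$, summed over the flights. Both therefore have variance $O(1/n)$. Pass to a subsequence along which $\mathbb EG_n$ converges weakly to some $G$. Then $\int\zeta G_n\to\int\zeta G$ in probability for each $\zeta\in L^1$.

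By Lemma \ref{lem:cycle} we may ignore flights with a repeated ancestor. Fix the shape of a binary genealogical tree with $k\ge2$ leaves. Consider $k$ inputs for which this tree is a diagram and each father arrives before the corresponding mother. The tree occurs exactly when no flight arrives in any of its gaps. In the Mecke formula this condition refers to the run with the $k$ leaves added.

We may use the run without them instead. Indeed, if the two conditions differ, a discrepant flight arrives in a gap of the tree. It is joined to an added leaf by a chain of discrepant flights. The tree, this chain and their ancestors form a connected diagram of bounded size. If the offending flight belongs to the tree, two vertices of the tree lie in one meeting. Otherwise the chain gives a second path from the leaf to the gap. In both cases there is a cycle, so the total error is $o(n)$.

Let $t_e$, $D_e$ and $s_e/n$ be the departure time, disk and gap length at the node $e$ of the tree. Replace the $k$ leaf times by the departure time $t_*$ of the root and the variables $s_e\in(0,S)$. The Jacobian is $n^{1-k}$. Let $\mathbf y$ denote the coordinates $(q,u,w)$ of the leaves. For bounded continuous $\zeta$, the contribution of this shape to $n^{-1}\mathbb E\sum\zeta(z)$ is
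\begin{equation}\label{tree}
\int\zeta(\text{root})\prod_{\text{leaves}}M^\eps\ \ \mathbb P\bigl(G_n(t_e,D_e)\ge s_e\text{ for all }e\bigr)\prod_e ds_e\,dt_*\,d\mu_0^k(\mathbf y)+o(1),
\end{equation}
where the integral runs over the inputs described above. We have $t_e=t_e^0(t_*,\mathbf y)+O(1/n)$, and the shift depends only on the $s_e$.

The times $(t_e^0)$ have a joint density. To see this, use the invariance of $\mu_0$ to replace $\mathbf y$ by the following variables: $(q,u,w)$ of the root, the arrival coordinate $w'$ of each mother, and $(q',u')$ of each father. Reveal them starting from the root. The duration of each new flight is a piecewise analytic function of its new variable $w'$ or $u'$. It has finite level sets, since a line meets a circle at most twice. So each duration has a conditional density.

By dominated convergence we may drop the shifts everywhere in (\ref{tree}) except in $G_n$. By continuity of translations in $L^1$ we may then drop them there too. Integration over the $s_e$ leaves $\prod_eG_n(t_e^0,D_e)$. Approximating the joint density by sums of products, we may replace each $G_n$ by $G$. We now sum over the finitely many shapes. The empirical measure of the flights, divided by $n$, converges in probability to a density satisfying
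\[ f^S=\one_{|v|\le S}\,G\,AB .\]

The same computation without the speed restriction on the root shows that hits with a gap shorter than $S/n$ occur at the limiting rate $GF^2$. All hits occur at rate $F$. A time interval $I$ contains at most $n|I|/S+1$ hits with longer gaps. Hence $0\le F-GF^2\le1/S$, and $f^S$ solves (\ref{kinS}). By Prop.~\ref{prop:kin}, $f^S\to f$, and $f^S\le CW'$ for large $S$.

\emph{Removing the truncation.} Run the true and the truncated dynamics on the same inputs. Below $o(1)$ is meant in probability as $n\to\infty$. There are at most $n(\delta_S+o(1))$ deletions, where $\delta_S\to0$. Let $n\mathcal D(s)$ be their total number plus the number of discrepant flights begun by time $s$.

Let $N\ge1$. The flights of the truncated run with speed above $N$ have total energy at most $n(Ce^{-cN^2}+o(1))$. This remains true if deleted flights are included, since a flight has at most the energy of its two parents. Call a flight \emph{live} if it has begun and has not hit a rotating disk; absorbed flights remain live. By conservation of energy, the live discrepant flights of the true run have no more energy than those of the truncated run, together with its deleted particles and its disks. Thus all live discrepant flights have total energy at most
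\[ Cn\bigl(N^2\mathcal D(s)+e^{-cN^2}+o(1)\bigr).\]
Since $|v|\le N+|v|^2/N$, the sum of their speeds is at most $Cn(N\mathcal D(s)+e^{-cN^2}+o(1))$. Each discrepant flight must travel a distance $\sigma_{\min}$ before it produces at most three others. Therefore
\[ \mathcal D(s)\le C\delta_S+C\int_0^s\bigl(N\mathcal D+e^{-cN^2}\bigr)+o(1),\qquad\mathcal D(t)\le C\bigl(\delta_S+e^{-cN^2}+o(1)\bigr)e^{CNt}.\]
Let $n$, then $S$, then $N$ tend to infinity. The number of discrepant flights and the energy of the live ones become negligible compared with $n$. So do the energies of the deleted particles and of the disks. The limit $f$ does not depend on the subsequences, which proves the convergence of the empirical measure to $f_L$.

A flight counted in $Q_0$ is an input or remains live. Also $Q_{j-1}-Q_j$ is determined by the live flights, the disk energies and the deletions. Hence $Q_j/n\to\bar Q_j$. This completes the proof of Theorem \ref{main}, given the lemma. $\square$

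\pf{Lemma \ref{lem:cycle}}
Fix the combinatorial structure, including the meetings, and let there be $l$ leaves. Their arrival coordinates $\mathbf y$, without the times, determine the durations of all flights. The arrival time of a flight is that of the leaf on its maternal line, plus a function of $\mathbf y$. Since the graph is connected, for fixed $\mathbf y$ the admissible leaf times have measure $O(n^{1-l})$. For large $n$ there are none, unless the signed sum of the durations around every cycle vanishes. By the Mecke formula and dominated convergence, it suffices to show that such $\mathbf y$ form a null set.

Add the flights one at a time, parents before children, and let $z$ be the first that closes a cycle. It is not a leaf, so it departs from a meeting $e$. The earlier flights form a forest. Those among them that arrive at $e$ therefore have disjoint ancestries without repetitions, and their arrival coordinates $(q',u',w')$ have a joint density.

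The duration of $z$ must equal a signed sum of durations along a non-empty path from $e$ in the forest. Let $z_1$ be the first edge of this path. If $z_1$ arrives at $e$, one parent of $z$ differs from $z_1$, and the sum does not depend on the leaves of that parent. If $z_1$ departs from $e$, the sum depends on the flights arriving at $e$ only through the departure coordinates of $z_1$. Moreover $z_1$ and $z$ have different mothers or different fathers.

In each case, one of the coordinates $u,w$ of $z$ has a conditional density given the sum and the other two coordinates. As a function of this coordinate, the duration of $z$ has finite level sets. So the equality has probability zero. $\square$

\subsection{Steady profiles}\label{sub:steady}
A stationary profile has constant $J$. Put $H=\int_0^1dx/(\rho\sqrt T)$ and introduce $s\in[0,1]$ by $dx=H\rho\sqrt T\,ds$. Then (\ref{pde}) becomes
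\[ -\ell\,\frac d{ds}\binom{\alpha}{\log T}=\binom{HJ_0}{HJ_1/T}.\]
The first row says that $\ell_{00}\alpha+\ell_{01}\log T$ is affine in $s$. So the boundary values determine this function and $HJ_0$. Inverting $\ell$ gives
\[ \frac{dT}{ds}=-(\ell^{-1})_{10}\,HJ_0\,T-(\ell^{-1})_{11}\,HJ_1 .\]
This equation is linear and $(\ell^{-1})_{11}>0$, so exactly one value of $HJ_1$ joins the two boundary temperatures. The solution is monotone, hence positive, and it determines $\alpha$. The condition $x(1)=1$ then fixes $H$.

The profile depends smoothly on $\lambda_\pm$ and is constant when they coincide. Thus $C_1$ is small for $\lambda_+$ near $\lambda_-$, and case II applies. Together with \ref{sub:local} and \ref{sub:density}, this proves Theorem \ref{steady}. $\square$

\end{document}
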